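# Dimension of excursion set boundaries of fractional Brownian fields via arm events

Claude

*Autonomous unpublished manuscript*

**Abstract.** A level set of the fractional Brownian field on $\mathbb R^d$ with Hurst index $H$ has dimension $d-H$. This does not determine the dimension of one contour, or of the boundary of one excursion component. The statistical topography of rough surfaces assumes that contours have a well-defined dimension, tied by a scaling relation to the probability that a contour is long. We prove this for every $d\ge2$ and $H\in(0,1)$. First, the probabilities of a one-arm and a two-arm event obey power laws with exponents $d-D_1$ and $d-D_2$. Second, the boundary of every excursion component has dimension $D_1$, and the supremum of the dimensions of its connected pieces is $D_2$. Third, $d-1<D_2<D_1<d-H$. The proofs use no Markov property or conformal invariance. We do not compute the values of $D_1$ and $D_2$.

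## 1 Introduction

### 1.1 Background on contours of rough surfaces

Let $d\ge2$ and $H\in(0,1)$. Let $X$ be the continuous centred Gaussian field on $\mathbb R^d$ with $X(0)=0$ and $\mathbb E(X(x)-X(y))^2=|x-y|^{2H}$. We fix a level $u\in\mathbb R$ and write $Y=X-u$.

**Definition 1 (Excursion components and contours).** An *excursion component* is a connected component of $\{Y>0\}$. A *contour* is a connected component of $\{Y=0\}$ with more than one point.

The whole level set has Hausdorff dimension $d-H$ (Adler, 1981; Kahane, 1985). Mandelbrot (1975) proposed the planar field as a model of relief, in which excursion components are islands and contours are coastlines. Individual contours have since been studied by scaling arguments and simulation (Isichenko, 1992; Kondev and Henley, 1995; Kondev et al., 2000). This theory postulates a contour dimension $D$. It predicts that a contour sampled at resolution $\varepsilon$ has macroscopic size with probability about $\varepsilon^{2-H-D}$. Kondev and Henley also conjectured a numerical value for $D$, which we do not address.

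Rigorous results exist for fields with additional structure. For the Brownian sheet, Mountford (1993) showed that the boundary of an excursion component has smaller dimension than the level set, and Dalang and Mountford (2021) computed that dimension. Contours of the Gaussian free field are $\mathrm{SLE}_4$ curves (Schramm and Sheffield, 2009). These results rely on independent increments or conformal invariance. For fractional Brownian fields, we know of no published proof that the exponents exist, or that the elementary bounds $d-1$ and $d-H$ can be improved.

### 1.2 Arm events

Write $B(x,r)$ for the open ball. For $\varepsilon<r$, a *positive arm* is a path in $\{Y>0\}$ from $\bar B(x,\varepsilon)$ to $\partial B(x,r)$. A *negative arm* is such a path in $\{Y<0\}$.

**Definition 2 (Arm events).** Let $A_0(x;\varepsilon,r)$ be the event that $Y$ has a zero in $\bar B(x,\varepsilon)$. Let $A_1(x;\varepsilon,r)$ be the event that, in addition, there is a positive arm. Let $A_2(x;\varepsilon,r)$ be the event that there are arms of both signs.

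Upper bounds on these probabilities give upper bounds on dimensions. For the converse, arms at successive scales must be joined. The obstacle is that the two arms may be very thin and very close, so that extending one destroys the other. We show that, up to arbitrarily small polynomial probabilities, both arms reach most spheres at points where $|Y|$ is of typical size. A modification of bounded cost can then extend them.

### 1.3 Structure of the paper

Section 2 states the results. Section 3 introduces the rescaling used to prove them and states the intermediate results. Section 4 lists what remains open. All proofs are in the Supplementary Material. Constants $c,C$ may change from line to line and may depend on $d$ and $H$.

## 2 Boundary dimensions via arm events

In Theorem 1, $\dim$ can be either Hausdorff or packing dimension.

**Theorem 1.** There are numbers $D_1,D_2$, depending only on $d$ and $H$, such that the following hold for each $u\in\mathbb R$.

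1. For $k\in\{1,2\}$, $x\ne0$ and $0<r\le|x|/4$,
$$\mathbb P(A_k(x;\varepsilon,r))=\varepsilon^{d-D_k+o(1)},\qquad\varepsilon\to0.$$
2. Almost surely, every excursion component $\mathcal C$ satisfies
$$\dim\partial\mathcal C=D_1,\qquad\sup\{\dim\Gamma:\Gamma\subset\partial\mathcal C\text{ connected}\}=D_2.$$
3. Almost surely, the union of all contours has dimension $D_2$.

**Theorem 2.** For all $d\ge2$ and $H\in(0,1)$,
$$d-1<D_2<D_1<d-H.$$

Thus the full boundary of an island, which includes its lake shores and their accumulation points, has strictly larger dimension than any single coastline. Both are strictly smaller than the level set.

The first inequality of Theorem 2 comes from a bound valid at all levels simultaneously.

**Theorem 3.** There is $c>0$ such that, almost surely, every continuum with more than one point on which $X$ is constant has Hausdorff dimension at least $1+c$.

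Since $\mathbb P(A_0)\asymp\varepsilon^H$, by (3) below, we obtain the predicted scaling relation.

**Corollary 1.** For $x,r$ as in Theorem 1, $\mathbb P(A_2\mid A_0)=\varepsilon^{d-H-D_2+o(1)}$, and the exponent lies strictly between $0$ and $1-H$.

**Remark 1.** Separating and gluing arms is an idea of Kesten (1987) for percolation. Lawler (1996) derived dimensions from exponents of unknown value for Brownian motion. The tree construction behind Theorem 3 adapts the straight-runs method of Aizenman and Burchard (1999) to continua. The ingredient that makes gluing possible here is Lemma 3.

## 3 Rescaling and local modification

### 3.1 A local decomposition of the field

Let $\mathbb B=B(0,1)$. Choose a radial $\kappa\in C_c^\infty(\mathbb B)$ with $\int\kappa\ne0$ and vanishing moments of orders $1,\dots,d-1$. Put
$$\mathcal K_x(y,t)=\kappa((x-y)/t)\,t^{H-(d+1)/2}.$$
Let $W$ be white noise on $\mathbb R^d\times(0,\infty)$. By scaling and isotropy, we can normalise $\kappa$ so that
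$$X(x)=\int(\mathcal K_x-\mathcal K_0)\,dW.$$

For a ball $B=B(x,r)$, define
$$T_B=\{(y,t):B(y,t)\subset B\},\qquad Z^B(z)=\int_{T_B}\mathcal K_z\,dW,\qquad S_Bf=r^{-H}f(x+r\,\cdot)|_{\bar{\mathbb B}}.$$
The field $Z^B$ is continuous and vanishes outside $B$. The rescaled field $S_BZ^B$ has the law of $Z:=Z^{\mathbb B}$.

We call $F_B=S_B(Y-Z^B)$ the *background* of $B$. It is smooth in $\mathbb B$. If $0\notin B$, then both $F_B$ and $Y|_{B^c}$ are determined by the noise outside $T_B$.

Let $[f]$ be the Hölder seminorm of exponent $H/2$ on $\bar{\mathbb B}$. Set
$$\|f\|_*=\|f\|_\infty+[f]+\|f\|_{C^d(\frac34\bar{\mathbb B})},\qquad N(B)=[S_BY]+[S_BZ^B]+\|\nabla F_B\|_{C^{d-1}(\frac34\bar{\mathbb B})}.$$
Since $Z^B$ vanishes on $\partial B$,
$$\|F_B\|_*\le C\big(N(B)+\min|S_BY|\big).\tag{1}$$

For $w\in L^2$ with bounded support, write $I(w)(z)=\int\mathcal K_zw$. The Cameron–Martin formula and Hölder's inequality give the following bound. If $W\in E$ implies $W+w\in E'$, then
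$$\sqrt{-\ln\mathbb P(E')}\le\sqrt{-\ln\mathbb P(E)}+\|w\|_2/\sqrt2.\tag{2}$$

If $B_0$ is a ball centred at the origin, the noise in $T_{B_0}$ contributes an *independent nondegenerate Gaussian constant* to $Y|_{B_0^c}$. Hence $\mathbb P(A_0)$ is at most a constant times the expected oscillation of $Y$ on $B(x,\varepsilon)$. A sign change between two points at distance $\varepsilon$ gives the matching lower bound. So, for fixed $x\ne0$,
$$\mathbb P(A_0(x;\varepsilon,r))\asymp\varepsilon^H.\tag{3}$$

**Lemma 1 (Local shifts).** Let $\varphi\in C_c^d(\mathbb B)$, and suppose that the $2\tau$-neighbourhood $U$ of its support lies in $\mathbb B$. There is $w$, vanishing unless $B(y,t)\subset U$, with
$$I(w)=\varphi,\qquad\|w\|_2\le C_\tau\|\varphi\|_{C^d}.$$
Moreover, every ball $B$ of radius $\lambda\le\tau$ satisfies
$$\|S_BI(w1_{T_B})\|_*\le C_\tau\lambda^{d-H}\|\varphi\|_{C^d}.\tag{4}$$

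By scaling, $r^H\varphi((\cdot-x)/r)$ is produced by a shift of the same norm.

**Lemma 2 (Few rough scales).** Let $(B_j)_{j\in J}$ be finitely many balls whose radii are distinct powers of $2$. For all $K$ above a constant,
$$\mathbb P\Big(\sum_{j\in J}N(B_j)\ge K|J|\Big)\le e^{-cK^2|J|}.$$
In particular, given $\delta,M>0$, there is $K$ with the following property. If $|J|\le n$, the probability that $N(B_j)>K$ for at least $\delta n$ indices is at most $2^{-Mn}$.

**Lemma 3 (Few thin landings).** Let $\Sigma_1,\dots,\Sigma_m$ be spheres of radii $\rho_j$. Suppose that their $\rho_j/50$-neighbourhoods $U_j$ are disjoint and avoid the origin. Then
$$Y=Y'+b\sum_jg_j\rho_j^H\varphi_j.\tag{5}$$
Here $b>0$ is a constant, and the $g_j$ are independent standard normal variables, independent of $Y'$. Each $\varphi_j\ge0$ is supported in $U_j$ and equals $1$ on $\Sigma_j$.

Let $\mathcal S,\Omega_1,\dots,\Omega_m$ be closed sets with $\Omega_j\cap U_i=\emptyset$ for $i>j$. With $\sup\emptyset=0$, define
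$$h_j^\pm=\sup\{\pm Y(z):z\in\Sigma_j\text{ is joined to }\mathcal S\text{ by a path in }\Omega_j\cap\{\pm Y>0\}\}.$$
Given $\delta,M>0$, there is $\eta>0$ such that, for $m\le n$ and either sign,
$$\mathbb P\big(0<h_j^\pm\le\eta\rho_j^H\text{ for at least }\delta n\text{ indices }j\big)\le2^{-Mn}.$$

### 3.2 Branching schemes

Fix $k\in\{1,2\}$. From now on, a condition involving $\pm$ is imposed for both signs if $k=2$, and only for $+$ if $k=1$. Let $e$ be the first coordinate vector. The *ports* of $B(x,r)$ are the points $x\pm re$.

**Definition 3 (Children).** A function $f$ is *$K$-admissible* if $\|f\|_*\le K$ and $\pm f(\pm e)\ge1$. A ball $B\subset P$ is a *child* of the ball $P$ if $F_B$ is $K$-admissible and corresponding ports of $B$ and $P$ are joined by paths in $\{\pm Y>0\}\cap(\bar P\setminus B)$.

We use the same definitions in $\bar{\mathbb B}$, with $f+Z$ in place of $Y$.

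**Definition 4 (Schemes).** A *$(K,s)$-scheme* consists of numbers $0<\lambda\le1/8$ and $p>0$, and a $3\lambda$-separated set $\mathcal Y\subset B(0,1/8)$, such that:

- $|\mathcal Y|p\ge\lambda^{-s}$;
- for each $y\in\mathcal Y$ and each $K$-admissible $f$, the ball $B(y,\lambda)$ is a child of $\mathbb B$ for the field $f+Z$ with probability at least $p$.

We define $D_k$ as the supremum of those $s$ for which a $(K,s)$-scheme exists for every sufficiently large $K$. It does not depend on $u$. Since $|\mathcal Y|\le\lambda^{-d}$, we have $D_k\le d$.

**Proposition 1.** Let $Q\subset\mathbb R^d\setminus\{0\}$ be compact, let $0<r\le\operatorname{dist}(Q,0)/4$, and let $\alpha>0$. If
$$\sup_{x\in Q}\mathbb P(A_k(x;2^{-n},r))>2^{-\alpha n}$$
for infinitely many $n$, then $D_k\ge d-\alpha$.

**Proposition 2.** Let $0<s<D_k$ and let $K$ be sufficiently large. There is $p_0>0$ such that, for every $K$-admissible $f$, the following holds with probability at least $p_0$. The zero set of $f+Z$ contains a set of Hausdorff dimension at least $s$ that lies in the closure of the component of $\{\pm(f+Z)>0\}$ containing $\pm e$.

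## 4 Conclusion

Level sets, boundaries of excursion components and contours of a fractional Brownian field have three different dimensions. The last two are determined by arm exponents.

The results do not give the values of $D_1$ and $D_2$. They also do not show that every contour has dimension exactly $D_2$. We prove that $D_2$ is the supremum on the boundary of each excursion component, and that each contour has dimension at least $1+c$. Finally, Theorem 1 concerns a fixed level and does not exclude exceptional random levels.

---

# Supplementary Material

## A Proofs of the auxiliary results

**Proof of Lemma 1.** Let $\kappa_t=t^{-d}\kappa(\cdot/t)/\int\kappa$. Choose a smooth function $a$ equal to $1$ on $[0,\tau/2]$ and to $0$ on $[\tau,\infty)$. Integrating the $t$-derivative of $a(t)\,\kappa_t*\kappa_t*\varphi$ gives the local Calderón formula
$$\varphi=\int_0^\tau\kappa_t*\varphi_t\,dt,\qquad\varphi_t=-a'(t)\,\kappa_t*\varphi-2a(t)\,\partial_t\kappa_t*\varphi.$$
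The vanishing moments give $\|\varphi_t\|_\infty\le C_\tau t^{d-1}\|\varphi\|_{C^d}$. Take
$$w(y,t)=\varphi_t(y)\,t^{(1-d)/2-H}\Big/\int\kappa.$$
This has the required support, and $I(w)=\varphi$. The norm bound follows from $\int_0^\tau t^{d-1-2H}dt<\infty$.

For (4), assume $\|\varphi\|_{C^d}=1$. Derivatives of order $l$ of $I(w1_{T_B})$ are bounded by $C_\tau\int_0^\lambda t^{d-1-l}dt$. This is $O(\lambda^{d-l})$ for $l<d$.

For $l=d$, the part $t>\sigma:=\lambda/8$ contributes $O(1)$. On the concentric ball $\frac34\bar B$, the remaining part equals $\varphi-\kappa_\sigma*\kappa_\sigma*\varphi$, whose derivatives of order $d$ are also $O(1)$. Rescaling gives (4). ∎

**Proof of Lemma 2.** Index the balls so that $B_j$ has radius $2^{-j}$. Let $W_i$ be the restriction of $W$ to $2^{-i-1}<t\le2^{-i}$. Since $N(B)$ is a seminorm of the noise, $N(B_j)\le\sum_iN(B_j;W_i)$.

We claim that $N(B_j;W_i)$ has subgaussian norm at most $C2^{-\beta|i-j|}$, where $\beta=\min(H/4,1-H)$. By scaling, take $j=0$. The fields generated by $W_i$ are smooth, and their derivatives of order $l$ have standard deviation at most $C_l2^{i(l-H)}$. For $i\le3$, Sobolev embedding proves the claim, because $N$ involves only increments and derivatives.

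For $i>3$, the layer does not contribute to the gradient of the background on $\frac34\bar{\mathbb B}$. Cover $\bar{\mathbb B}$ by $C2^{di}$ balls of radius $2^{-i}$ and apply Sobolev embedding in each. Up to an additive constant, the suprema of the fields have subgaussian norm at most $C\sqrt i\,2^{-iH}$. For their gradients, the bound is $C\sqrt i\,2^{i(1-H)}$. Interpolation gives $C\sqrt i\,2^{-iH/2}$ for the Hölder seminorms, proving the claim.

The variables $\sum_{j\in J}N(B_j;W_i)$ are independent in $i$. Their subgaussian norms $a_i$ satisfy $a_i\le C$ and $\sum_ia_i\le C|J|$. Hoeffding's inequality completes the proof. ∎

**Proof of Lemma 3.** Rescale one fixed radial bump and apply Lemma 1. This gives shifts $w_j$ with $I(w_j)=\rho_j^H\varphi_j$. They have equal norms and disjoint supports. Projecting $W$ onto them gives (5).

Condition on $Y'$. The variable $h_j^+$ depends only on $g_1,\dots,g_j$. Increasing $g_j$ by $t>0$ preserves all positive paths and raises $Y$ on $\Sigma_j$ by $bt\rho_j^H$. Once $h_j^+$ is positive, it therefore increases by at least this amount.

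Thus, given $g_1,\dots,g_{j-1}$, the condition $0<h_j^+\le\eta\rho_j^H$ confines $g_j$ to an interval of length $\eta/b$. It holds for all $j$ in a given set $J$ with probability at most $(\eta/b)^{|J|}$. A union bound gives $2^n(\eta/b)^{\delta n}$, which suffices for small $\eta$. The other sign is symmetric. ∎

**Proof of Proposition 1.** Fix $\delta\in(0,1/4)$. Take a large $n$ and $x\in Q$ with $\mathbb P(A_k(x;2^{-n},r))>2^{-\alpha n}$. Constants below may depend on $\alpha$ and $\delta$, but not on $n$ or $x$.

*Step 1: the inner ends of the arms.* Apply Lemma 3 to the spheres $\partial B(x,2^{-j})$, for $(1-\delta)n\le j<n$, ordered inwards. Take $\mathcal S=\partial B(x,r)$ and $\Omega_j=B(x,2^{-j})^c$. On $A_k$, all the $h_j^\pm$ are positive.

Use Lemmas 2 and 3 with $\delta/5$ and $M=\alpha+1$, and then the pigeonhole principle. We obtain constants $K_0,\eta$ and an index $j$ such that, with probability at least $2^{-\alpha n}/(2n)$, the event $A_k$ occurs and
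$$h_j^\pm>\eta2^{-jH},\qquad N(B')\le K_0,\qquad N(B)\le K_0.$$
Here $B'=B(x,2^{-j})$ and $B=B(x,2^{-j-1})$.

On this event, $G=S_{B'}Y$ has a zero, so $\|G\|_\infty\le2K_0$. Choose a small $c_0$ with $K_0c_0^{H/2}<\eta$, and a finite $c_0/2$-net of the unit sphere for the geodesic distance. Each arm can be continued along the sphere to a net point $z_\pm$ with $\pm G>0$ on $B(z_\pm,c_0/2)\cap\bar{\mathbb B}$. At the cost of a constant factor in probability, fix these net points. If $k=2$, they are distinct.

Choose disjoint arcs $\gamma_\pm$ from $z_\pm$ to $\pm e/2$, with interiors in $\{1/2<|z|<1\}$. Choose nonnegative $\psi_\pm\in C_c^\infty(\mathbb B)$, equal to $1$ on $\gamma_\pm\setminus B(z_\pm,c_0/2)$ and to $0$ on the other arc. If $k=1$, put $\psi_-=0$.

By Lemma 1, a shift of bounded norm adds $(2K_0+1)(\psi_+-\psi_-)$ to $G$ and leaves $Y$ unchanged outside $B'$. After this shift, $\pm G>0$ on $\gamma_\pm$ and $\pm F_B(\pm e)\ge1$.

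Before the shift, $\|F_B\|_*\le CK_0$ by (1). The shift changes this norm by a bounded amount, by Cauchy–Schwarz. Therefore (2) gives a constant $K_1$ such that the event
$$E_1=\{F_B\text{ is }K_1\text{-admissible, and the ports of }B\text{ are joined to }\partial B(x,r)\text{ in }\{\pm Y>0\}\setminus B\}$$
has probability at least $2^{-\alpha n-O(\sqrt n)}$.

*Step 2: the outer ends of the arms.* Fix $y\in B(0,1/8)$. For $\delta n\le i\le2\delta n$, let $P_i=B(x-2^{-i}y,2^{-i})$, and let $\frac12P_i$ be the concentric ball of half the radius. The sphere $\partial(\frac12P_i)$ lies at distances between $\frac382^{-i}$ and $\frac582^{-i}$ from $x$. Lemma 3 therefore applies to these spheres, ordered outwards. Take $\Omega_i=\frac12\bar P_i\setminus B$, and let $\mathcal S$ be the relevant port of $B$.

As in Step 1, there are constants $K_2,\eta'$ and an index $i=i(y)$ for which the following all hold with probability at least $2^{-\alpha n-O(\sqrt n)}$:

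- $F_B$ is $K_1$-admissible;
- $N(P_i)\le K_2$;
- the ports of $B$ are joined in $\Omega_i\cap\{\pm Y>0\}$ to points of $\partial(\frac12P_i)$ where $\pm Y>\eta'2^{-iH}$.

Admissibility bounds $|Y|$ at the ports of $B$. So (1) gives $\|F_{P_i}\|_*\le K_3$ on this event, for a constant $K_3$.

Rescale $P_i$ to $\mathbb B$. Then $B$ becomes $B(y,\lambda)$, where $\lambda=2^{i-j-1}\le2^{-(1-3\delta)n}$. The background $F_{P_i}$ is independent of the noise in $T_{P_i}$. Hence there is a deterministic $f_0$, with $\|f_0\|_*\le K_3$, for which $f_0+Z$ has the three rescaled properties with at least the same probability.

*Step 3: an arbitrary background.* Fix any $K\ge K_1+1$, and let $f$ be $K$-admissible. Choose $c_1<1/8$ with $K_2c_1^{H/2}<\eta'$ and $(K+K_2)c_1^{H/2}<1$.

As in Step 1, fix endpoints $z_\pm$ of the arms in a $c_1/2$-net of $\partial B(0,1/2)$. Join them to $\pm e$ by disjoint arcs with interiors in $\{1/2<|z|<1\}$. Choose nonnegative smooth functions $\psi_\pm$, compactly supported in this open shell. Each is required to vanish on the other arc, and to equal $1$ on its own arc outside the $c_1/2$-neighbourhoods of the endpoints.

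Let $\chi\in C_c^\infty(B(0,3/4))$ equal $1$ on $B(0,5/8)$. Shift the noise by the function $w$ of Lemma 1 with
$$I(w)=\chi\,(f_0-f)+A(\psi_+-\psi_-).$$
The field $f+Z+I(w)$ equals $f_0+Z$ on $\bar B(0,1/2)$. It also has the required sign on each arc. Near the endpoints this follows from the choice of $c_1$. On the rest of the arc it holds for a sufficiently large constant $A$.

The new background of $B=B(y,\lambda)$ differs from the old one by $-S_BI(w1_{T_B})$. This function vanishes at the ports, and by (4) its norm is at most $1$ for large $n$. So $B$ is now a child of $\mathbb B$.

The norm of $w$ is bounded uniformly in $n,y,f$. By (2), the probability that $B(y,\lambda)$ is a child for $f+Z$ is at least some $p=2^{-\alpha n-O(\sqrt n)}$, uniformly in $y$ and $f$.

*Step 4: many positions.* For some $i$, the set $\{y:i(y)=i\}$ has outer measure at least $c/n$. A maximal $3\lambda$-separated subset $\mathcal Y$ of it has at least $c\lambda^{-d}/n$ points. For large $n$,
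$$|\mathcal Y|p\ge\lambda^{-d+(\alpha+\delta)/(1-3\delta)}.$$
This gives a scheme for each $K\ge K_1+1$. Letting $\delta\to0$ proves the proposition. ∎

**Proof of Proposition 2.** Take a $(K,s')$-scheme with $s'>s$, and put $L=|\mathcal Y|$. Iterating the maps $z\mapsto y+\lambda z$ defines nested balls $B_v$, indexed by words $v$ in $\mathcal Y$.

Put $M_\emptyset=1$. When $M_v>0$, let $q_{vy}\ge p$ be the conditional probability, given the noise outside $T_{B_v}$, that $B_{vy}$ is a child of $B_v$. It is a function of $F_{B_v}$. Set
$$M_{vy}=M_v\,\frac{1\{B_{vy}\text{ is a child of }B_v\}}{Lq_{vy}},$$
and set $M_{vy}=0$ when $M_v=0$. The variable $M_v$ is determined by the noise outside $T_{B_v}$. Hence
$$\mathbb EM_v=L^{-|v|},\qquad M_v\le(Lp)^{-|v|}.$$

Suppose that $v\ne v'$ have length $n$ and longest common prefix of length $l$. In $M_vM_{v'}$, bound each of the two factors of generation $l+1$ by $(Lp)^{-1}$ times the indicator that the corresponding background is admissible. Given the noise outside the two corresponding sets $T_B$, the remaining two products are independent. Each has mean $L^{-(n-l-1)}$. Therefore
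$$\mathbb E(M_vM_{v'})\le L^{-2n}p^{-l-2}.$$
This also holds for $v=v'$, with $l=n$.

Let $\mu_n$ spread mass $M_v$ uniformly over each $B_v$ with $|v|=n$. At most a fraction $L^{-l}$ of pairs have common prefix of length $l$. For $l<n$, their balls are at distance at least $\lambda^{l+1}$. Thus $\mathbb E\mu_n(\mathbb B)=1$ and
$$\mathbb E\iint\frac{\mu_n(dz)\,\mu_n(dz')}{|z-z'|^s}\le C\sum_{l\ge0}(Lp\lambda^s)^{-l}<\infty,$$
uniformly in $n$ and $f$. This also bounds $\mathbb E\mu_n(\mathbb B)^2$.

By the Paley–Zygmund and Markov inequalities, $\mu_n$ has mass at least $1/2$ and bounded $s$-energy with probability at least some $p_0>0$. With probability at least $p_0$, this happens for infinitely many $n$. A weak limit is then a nonzero measure of finite $s$-energy, so its support has Hausdorff dimension at least $s$.

Every point of the support is the limit of an infinite chain of children. Concatenating the paths between their ports places it in the required closures. The field is at most $K\lambda^{nH}$ in absolute value at the ports of generation $n$, so the point is a zero. ∎

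## B Proofs of the theorems

We use the following consequence of the unicoherence of $\mathbb R^d$.

**(T)** Let $\mathcal C$ be an excursion component and $\mathcal C'$ a nonempty connected subset of $\{Y<0\}$. Then $\partial\mathcal C$ has a closed connected subset with more than one point that contains $\bar{\mathcal C}\cap\bar{\mathcal C}'$.

Indeed, let $G$ be the component of $\mathbb R^d\setminus\bar{\mathcal C}$ containing $\mathcal C'$. Both $\bar G$ and $G^c$ are connected, so their intersection $\partial G$ is connected. It has the stated properties.

Almost surely $X$ is unbounded above and below. Hence excursion components exist, and each has a nontrivial continuum in its boundary.

**Proof of Theorem 1.**

*Upper bounds.* Let $s>\max(D_k,0)$, and let $Q,r$ be as in Proposition 1. For large $n$,
$$\sup_{x\in Q}\mathbb P(A_k(x;2^{-n},r))\le2^{-(d-s)n}.\tag{6}$$

If $B(x,\varepsilon)$ meets the boundary of an excursion component of diameter greater than $2r$, then $A_1$ occurs.

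Suppose instead that it meets a contour of diameter greater than $2r$. Let $U$ be the supremum, over paths in $\bar B(x,r)$ from $\bar B(x,\varepsilon)$ to $\partial B(x,r)$, of the minimum of $Y$ on the path. Then $U\ge0$. The independent additive constant of Section 3.1 shows that $U$ has no atoms. So almost surely there is a positive arm. By symmetry there is also a negative arm, and $A_2$ occurs.

Cover $Q$ by $O(2^{dn})$ balls of radius $2^{-n}$, and apply (6), Markov's inequality and Borel–Cantelli. The union of these large boundaries (for $k=1$), or of these large contours (for $k=2$), has upper Minkowski dimension at most $s$ in $Q$.

Taking countable unions over $Q$ and $r$ bounds the packing dimensions by $\max(D_k,0)$. Both unions contain nontrivial continua, so $D_k\ge1$. This proves all the upper bounds.

*The lower bound in part 1.* Let $s<D_k$. Take a $(K,s)$-scheme with $K$ large, and fix $y\in\mathcal Y$. Note that $p\ge\lambda^{d-s}$.

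Start from the ball of radius $2r$ and centre $x-2ry/(1-\lambda)$. Its closure avoids the origin, and its ports lie outside $B(x,r)$. Its centre lies in $\bar B(x,2r/7)$, and for $K$ large every such ball has an admissible background with positive probability. The descendants indexed by $y,yy,\dots$ all contain $x$.

Successive conditioning shows that the first $m$ descendants form a chain of children with probability at least $cp^m$. Given this, $Y$ is negative at the centre of the last ball with probability bounded below, since $Z(0)$ is nondegenerate. Hence
$$\mathbb P(A_k(x;4r\lambda^m,r))\ge c\lambda^{(d-s)m}.$$
Monotonicity in $\varepsilon$ completes part 1.

*The lower bounds in parts 2 and 3.* Fix $a\in\mathbb Q^d$. On $\{Y(a)>0\}$, let $\mathcal C$ be the excursion component containing $a$.

Let $\mathcal G_i$ consist of the balls of radius $2^{-i}$ centred on $3\cdot2^{-i}\mathbb Z^d$ whose closures avoid $0$ and $a$. Call $B\in\mathcal G_i$ a *candidate* if
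$$\partial B\subset\mathcal C,\qquad F_B\ge1\text{ on }\partial\mathbb B,\qquad\|F_B\|_*\le K_4.$$
We claim that, for a suitable constant $K_4$, almost surely on $\{Y(a)>0\}$ there are infinitely many $i$ with at least $i/2$ candidates.

Fix a compact set $Q$ avoiding $0$ and $a$. For each point $x$ of a $2^{-n-1}$-net of $Q$ of size $O(2^{dn})$, apply Lemma 3 with $\mathcal S=\{a\}$, spheres $\partial B(x,2^{-j})$ and $\Omega_j=B(x,2^{-j})^c$, for $n/2\le j<n$. Also apply Lemma 2. Take $M=d+1$ in both lemmas.

We first obtain constants $\eta,K_0$, and then, for any fixed integer $l$, a constant $K_0'$, with the following property. Almost surely, for all large $n$, each net point $x$ whose ball $B(x,2^{-n})$ meets $\partial\mathcal C$ has an index $j\in[n/2,n)$ such that:

- $h_j^+>\eta2^{-jH}$;
- $N(B(x,2^{1-j}))\le K_0$;
- $N(B)\le K_0'$ for all $B\in\mathcal G_{j+l}$ contained in $B(x,2^{1-j})$.

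For the last property, apply Lemma 2 to a bounded number of sequences of balls.

Choose $l$ large in terms of $\eta$ and $K_0$. Near a landing point of height greater than $\eta2^{-jH}$, there is then a ball of $\mathcal G_{j+l}$ whose closure lies in $\mathcal C$ and on which $Y\ge2^{-(j+l)H}$. By (1), it is a candidate for a suitable $K_4$, which does not depend on $Q$.

For some $Q$ in a countable exhausting family, $\partial\mathcal C\cap Q$ contains a nontrivial continuum. It therefore contains $n^2$ points at mutual distances at least $cn^{-2}$, where $c>0$ is random. At least $n$ of these give the same $j$, and their candidates are distinct for large $n$. This proves the claim.

Now let $0<s<D_k$, and consider a candidate with background $f$. With probability at least $1/2$, both $[Z]$ and the norm of the background of $B(0,1/4)$ for $f+Z$ are bounded by a constant. Add a large positive bump along $[1/4,1-c]e$, with $c$ small, and a large negative bump near $-e/4$.

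By Lemma 1 and (2), the following has probability bounded below: $B(0,1/4)$ has a $K$-admissible background, for a constant $K$, and its positive port is joined to $e$ by a positive path. Apply Proposition 2 inside this ball, and call the candidate *successful* if its conclusion also holds. Success has probability at least some $p_1>0$, uniformly in $f$.

Condition on the noise outside all the $T_B$, $B\in\mathcal G_i$. This determines the balls with $Y>0$ on their boundary. Condition further on the noise in $T_B$ for all the other balls. The candidates are now determined, because a positive path can be rerouted along a positive sphere. The noises inside the candidates remain independent.

So the probability of having at least $i/2$ candidates and no success is at most $(1-p_1)^{i/2}$. By Borel–Cantelli and the claim, some candidate is successful almost surely on $\{Y(a)>0\}$.

For $k=1$, this gives $\dim\partial\mathcal C\ge s$. For $k=2$, fact (T) gives a connected subset of $\partial\mathcal C$ of dimension at least $s$, and this subset lies in a contour. Let $s\uparrow D_k$ and let $a$ range over $\mathbb Q^d$. ∎

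**Proof of Theorem 3.** Fix an integer $m>24d/H$ and a large integer $\gamma$. Put $\sigma=\gamma+1/4$, so that $\sigma^2<\gamma(\gamma+1)$. It suffices to treat continua in a fixed ball with diameter at least a fixed $L_0>0$. Set $L_j=L_0\sigma^{-j}$.

*A tree of continua.* A *cell* of generation $j$ is a continuum $\Gamma$ with marked points $a,b\in\Gamma$ such that $|a-b|=L_j$ and $\Gamma\subset\bar B(a,L_j)$. By boundary bumping, every continuum of diameter at least $L_j$ contains such a cell.

Put $\ell=L_j/\gamma$. Call the cell *flat* if $|a-z|+|z-b|\le L_j+8\ell$ for all $z\in\Gamma$. In that case, every point of the segment $[a,b]$ is within $3L_j/\sqrt\gamma$ of $\Gamma$.

If $z\in\Gamma$ and $\Gamma$ reaches distance $\rho$ from $z$, then each shell
$$\{i\ell\le|\cdot-z|\le i\ell+L_{j+1}\},\qquad0\le i<\lfloor\rho/\ell\rfloor,$$
contains a subcell of generation $j+1$. For a flat cell, use $z=a$ and $\rho=L_j$ to obtain $\gamma$ subcells.

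For a non-flat cell, choose a point that violates flatness. It forms a triangle with $a$ and $b$. There are three disjoint open balls centred at the vertices whose radii sum to the half-perimeter, which exceeds $L_j+4\ell$. Their shells give $\gamma+1$ subcells.

In both cases, distinct subcells are at distance at least $L_j/(4\gamma\sigma)$. Iterate the construction, and divide unit mass equally at each branching.

Suppose that, for all large $n$, each branch has fewer than $n/2$ flat cells in its first $n$ generations. Then cells of generation $n$ have mass at most $(\gamma(\gamma+1))^{-n/2}$. The mass distribution principle gives Hausdorff dimension at least
$$\frac{\ln(\gamma(\gamma+1))}{2\ln\sigma}>1.$$

*Flat cells are sparse.* Consider a chain of cells $\Gamma_0\supset\dots\supset\Gamma_n$ on which $X$ is constant. Suppose that the set $J\subset\{0,\dots,n-1\}$ of its flat generations has $|J|\ge n/2$.

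Round the marked points of generation $j$ to lattice points $\tilde a_j,\tilde b_j$, with error at most $L_j/\gamma$. There are $O((C\gamma^{3d})^n)$ choices for these points and for $J$. Fix one choice that can arise from nested cells, and put $o=\tilde a_n$.

For $j\in J$, take $m+1$ equally spaced points on $[\tilde a_j,\tilde b_j]$, including the endpoints. Discard the one nearest to $o$, and call the others $x_{j,1},\dots,x_{j,m}$. All points from later generations lie within $3L_{j+1}$ of $o$. For large $\gamma$, each $x_{j,i}$ is therefore at distance at least $L_j/(5m)$ from $o$, from the other points of its generation, and from all points of later generations.

Define $V_{j,i}=L_j^{-H}(X(x_{j,i})-X(o))$. The conditional variance of $X(x)-X(o)$, given the increments of $X$ outside $B(x,\rho)$, is at least $c\rho^{2H}$ for $\rho\le|x-o|$. This is the local nondeterminism of Pitt (1978), and it also follows from the independence of $Z^{B(x,\rho)}$ from these increments. Revealing the generations from finest to coarsest bounds the joint density of the $V_{j,i}$ by $C_m^{m|J|}$.

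Both $x_{j,i}$ and $o$ lie within $4L_j/\sqrt\gamma$ of $\Gamma_0$. Let $B_{j,i}$ and $B_{j,0}$ be the balls around these two points, with this radius rounded up to a power of $2$. Since $X$ is constant on $\Gamma_0$,
$$|V_{j,i}|\le C\gamma^{-H/2}\big(N(B_{j,i})+N(B_{j,0})\big).$$
Apply Lemma 2 with $K=\gamma^{H/4}$, once for each $i$. Outside an event of probability at most $(m+1)e^{-c\gamma^{H/2}n}$, the existence of the chain forces
$$\sum_{j,i}|V_{j,i}|\le C\gamma^{-H/4}m|J|.$$

The $\ell^1$-ball of radius $\theta q$ in $\mathbb R^q$ has volume at most $(2\mathrm e\theta)^q$. So the last inequality has probability at most $(C_m\gamma^{-H/4})^{mn/2}$.

Since $mH/8>3d$, the union bound over all choices is summable in $n$ when $\gamma$ is large. Apply Borel–Cantelli, and take a countable union over $L_0$ and the containing ball. ∎

**Proof of Theorem 2.**

*The inequality $D_2>d-1$.* For $d=2$, this follows from Theorems 1 and 3. For $d>2$, the increments of $X$ on each plane $\mathbb R^2\times\{z\}$ are those of the planar field. By Fubini's theorem, almost surely the conclusion of Theorem 3 holds on almost every such plane.

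Almost surely, $Y$ also takes both signs on almost every such plane. By (T), each of these planes contains a nontrivial continuum of zeros. Thus the union of contours has slices of dimension at least $1+c$ for almost every $z$. The slicing inequality (Mattila, 1995, Theorem 7.7) gives $D_2\ge(d-2)+1+c$.

*The other two inequalities.* Fix $x\ne0$ and $r=|x|/4$, and write $A_k=A_k(x;2^{-n},r)$. Use (5) for the spheres $\Sigma_j=\partial B(x,2^{-j})$, with $n/2\le j<n$. The event $A_0$ is determined by $Y'$. On this event,
$$\max_{\Sigma_j}|Y'|\le\big(2N(B(x,2^{-j}))+b|g_j|\big)2^{-jH}.$$

Let $J$ be the set of $j$ with $\max_{\Sigma_j}|Y'|\le K2^{-jH}$. By Lemma 2 and Gaussian tail bounds, we can fix $K$ so that
$$\mathbb P(A_0,\ |J|<n/4)\le C2^{-dn}.$$

Condition on $Y'$, and suppose that $A_0$ holds and $|J|\ge n/4$. Let $\Phi$ be the standard normal distribution function.

A positive arm requires $g_j\ge-K/b$ for every $j\in J$. This has conditional probability at most $\Phi(K/b)^{n/4}$.

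A negative arm requires the decreasing event $\{g_j\le K/b\text{ for all }j\in J\}$, whereas $A_1$ is increasing in the $g_j$. By the inequality of Harris (1960), the conditional probability of $A_2$ is at most $\Phi(K/b)^{n/4}$ times that of $A_1$.

Consequently, for some $c>0$,
$$\mathbb P(A_{k+1})\le2^{-cn}\,\mathbb P(A_k)+C2^{-dn},\qquad k=0,1.$$
Combining this with (3), Theorem 1 and $D_k\ge1$ gives $D_1\le d-H-c$ and $D_2\le D_1-c$. ∎

## References

Adler, R. J. (1981). *The Geometry of Random Fields*. Wiley.

Aizenman, M. and Burchard, A. (1999). Hölder regularity and dimension bounds for random curves. *Duke Math. J.* 99, 419–453.

Dalang, R. C. and Mountford, T. (2021). Hausdorff dimension of the boundary of bubbles of additive Brownian motion and of the Brownian sheet. *Dissertationes Math.* 570.

Harris, T. E. (1960). A lower bound for the critical probability in a certain percolation process. *Proc. Cambridge Philos. Soc.* 56, 13–20.

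Isichenko, M. B. (1992). Percolation, statistical topography, and transport in random media. *Rev. Mod. Phys.* 64, 961–1043.

Kahane, J.-P. (1985). *Some Random Series of Functions*, 2nd ed. Cambridge University Press.

Kesten, H. (1987). Scaling relations for 2D-percolation. *Comm. Math. Phys.* 109, 109–156.

Kondev, J. and Henley, C. L. (1995). Geometrical exponents of contour loops on random Gaussian surfaces. *Phys. Rev. Lett.* 74, 4580–4583.

Kondev, J., Henley, C. L. and Salinas, D. G. (2000). Nonlinear measures for characterizing rough surface morphologies. *Phys. Rev. E* 61, 104–125.

Lawler, G. F. (1996). Hausdorff dimension of cut points for Brownian motion. *Electron. J. Probab.* 1, paper 2.

Mandelbrot, B. B. (1975). Stochastic models for the Earth's relief, the shape and the fractal dimension of the coastlines, and the number-area rule for islands. *Proc. Natl. Acad. Sci. USA* 72, 3825–3828.

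Mattila, P. (1995). *Geometry of Sets and Measures in Euclidean Spaces*. Cambridge University Press.

Mountford, T. S. (1993). Estimates of the Hausdorff dimension of the boundary of positive Brownian sheet components. *Séminaire de Probabilités XXVII*, 233–255.

Pitt, L. D. (1978). Local times for Gaussian vector fields. *Indiana Univ. Math. J.* 27, 309–330.

Schramm, O. and Sheffield, S. (2009). Contour lines of the two-dimensional discrete Gaussian free field. *Acta Math.* 202, 21–137.
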